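# Hecke eigensheaves and Hitchin fibres: a proof of the Donagi–Pantev conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donagi and Pantev conjectured that non-abelian Hodge theory turns the geometric Langlands correspondence into Fourier–Mukai duality of Hitchin fibres. We prove this for every connected reductive group and every curve of genus at least two. The comparison holds over the whole stack of bundles, including the wobbly and unstable loci. We also show, with no genericity assumption, that the Higgs sheaf of the Hecke eigensheaf of an irreducible local system is supported on the predicted Hitchin fibre.

## 1. Introduction

Let $C$ be a smooth connected complex projective curve of genus at least $2$, with canonical bundle $K$. Fix a square root $K^{1/2}$. Let $G$ be a connected reductive group with Langlands dual $\check G$. Let $\mathcal M=T^*\mathrm{Bun}_G$ be the underived stack of Higgs bundles, $h:\mathcal M\to\mathcal B$ the Hitchin map, and $\mathcal M_b$ its scheme-theoretic fibres. Since $\mathfrak g^*/\!/G=\check{\mathfrak g}/\!/\check G$, the space $\mathcal B$ is also the Hitchin base of $\check G$.

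Call $b\in\mathcal B$ *generically regular* if its discriminant is not identically zero, and *transversal* if the discriminant has only simple zeros. Both conditions are open and dense.

An irreducible $\check G$-local system $\sigma$ on $C$ gives two objects.

- Geometric Langlands gives a Hecke eigensheaf $\mathcal F_\sigma$ on $\mathrm{Bun}_G$. It is a local system on the locus of very stable bundles.
- Non-abelian Hodge theory on $C$ [Si] gives a Higgs bundle $(\check E,\check\phi)$, lying over some $b\in\mathcal B$. If $b$ is transversal, duality of Hitchin fibres turns this point into a line bundle $\mathfrak L_\sigma$ on $\mathcal M_b$.

The **Donagi–Pantev conjecture** ([DP1]; [DPS, Conjecture 1.2]) concerns general $b$. It says that the local system $\mathcal F_\sigma$ corresponds, under Mochizuki's non-abelian Hodge correspondence, to a parabolic Higgs bundle whose spectral data over the very stable locus are $(\mathcal M_b,\mathfrak L_\sigma)$. Dimakis, Đinh and Xu invoke this conjecture to relate their Lagrangian correspondences to Hecke eigensheaves [DDX, §1.4.2].

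### Previous results

Duality of Hitchin fibres is due to Donagi–Pantev [DP2]; see also Chen–Zhu [CZ]. Its recent extensions to singular fibres, such as [To], concern the Higgs side alone. The sheaves $\mathcal F_\sigma$ exist for all $G$ by the proof of the geometric Langlands conjecture [GLC].

To my knowledge, the comparison was known for non-abelian groups only in the case of rank two bundles. Donagi–Pantev treated $\mathbb P^1$ with five parabolic points [DP3]. Donagi–Pantev–Simpson treated genus two explicitly, and proved the conjecture in rank two and arbitrary genus using Drinfeld's construction [DPS].

### New results

The theory of twistor $\mathcal D$-modules attaches to a semisimple perverse sheaf $\mathcal F$ on $\mathrm{Bun}_G$ a coherent sheaf $\mathrm{Dol}(\mathcal F)$ on $\mathcal M$ (§2.2). For a local system, this is the spectral sheaf of its Higgs bundle. Let $\delta=K_{\mathrm{Bun}_G}^{1/2}$ be the Beilinson–Drinfeld square root attached to $K^{1/2}$. We use the same symbol for its pullback to $\mathcal M$.

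**Theorem 1.1.** *Let $\sigma$ be an irreducible $\check G$-local system, and let $b$ be the Hitchin image of its Higgs bundle.*

**(a)** *The support of $\mathrm{Dol}(\mathcal F_\sigma)$ is contained in $h^{-1}(b)$.*

**(b)** *If $b$ is generically regular, then $\mathrm{Dol}(\mathcal F_\sigma)$ is a sheaf on the scheme-theoretic fibre $\mathcal M_b$. It is invertible on the locus of everywhere regular Higgs fields.*

**(c)** *If $b$ is transversal, then on all of $\mathcal M_b$,*
$$\mathrm{Dol}(\mathcal F_\sigma)\cong\mathfrak L_\sigma\otimes\delta^{-1}.$$

**Corollary 1.2 (the Donagi–Pantev conjecture).** *Suppose $b$ is transversal. Let $U$ be a smooth quasi-projective variety with a smooth map to the very stable locus, and let $f:U\times_{\mathrm{Bun}_G}\mathcal M_b\to U$ be the projection. The Higgs bundle attached by Mochizuki to the local system $\mathcal F_\sigma|_U$ is $f_*\mathfrak L_\sigma\otimes\delta^{-1}$, with its tautological Higgs field.*

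*In particular, on any smooth projective normal crossings compactification of $U$, this Higgs bundle extends to a polystable parabolic logarithmic Higgs bundle with vanishing parabolic characteristic numbers.*

The factor $\delta^{-1}$ is not displayed in [DPS, Conjecture 1.2]. It is the usual passage from half-twisted to untwisted $\mathcal D$-modules.

The proof uses the existence of $\mathcal F_\sigma$, so it does not give a new construction of eigensheaves. We do not compute the parabolic weights along the wobbly divisor.

### Method

The arguments in rank two use explicit descriptions of the eigensheaf or of the wobbly divisor. We use the Hecke equation instead. It lifts to twistor $\mathcal D$-modules and specializes to an equation between coherent sheaves (§4), which we then solve.

A convexity argument locates the support (§5). Localizing in $T^*C$ at an extremal eigenvalue removes the singularities of Schubert varieties and gives translation invariance (§6). Rationality of those singularities then controls the remaining points and identifies the line bundle (§7).

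The abelianized Hecke operators come from [DP2]. Computing Higgs direct images on a relative critical locus follows [La] and [DPS]. Krämer [Kr] used the functor $\mathrm{Dol}$ on abelian varieties.

## 2. Results used

Fix dual maximal tori $T,\check T$ and positive roots. Let $W$ be the Weyl group and $2\rho$ the sum of the positive roots of $G$. Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form $\langle\ ,\ \rangle$ that is positive definite on $X_*(T)\otimes\mathbb R$. For dominant $\mu\in X_*(T)$, let $V_\mu$ be the irreducible representation of $\check G$ with highest weight $\mu$.

### 2.1. Hecke eigensheaves

For dominant $\nu$, let $H^\nu$ classify tuples $(E,E',x,\beta)$. Here $\beta:E'\to E$ is an isomorphism away from $x\in C$, given by $z^{-\nu}$ in suitable trivializations on the formal disc with coordinate $z$. Put $\overline H^\mu=\bigcup_{\nu\le\mu}H^\nu$, with projections
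$$p=E'\in\mathrm{Bun}_G,\qquad q=(E,x)\in\mathrm{Bun}_G\times C.$$
Both $q$ and $(p,x)$ are fibre bundles whose fibres are Schubert varieties of dimension $d=\langle2\rho,\mu\rangle$.

A Hecke eigensheaf with eigenvalue $\sigma$ has isomorphisms
$$q_*(p^*\mathcal F\otimes\mathrm{IC}_\mu)\cong\mathcal F\boxtimes(V_\mu)_\sigma,\tag{2.1}$$
compatible with tensor products and fusion. Here $\mathrm{IC}_\mu$ is normalized to be perverse on the fibres of $q$. For irreducible $\sigma$ we use the following facts.

**(E1)** There is a Hecke eigensheaf $\mathcal F_\sigma$ whose first Whittaker coefficient is one-dimensional. Every Hecke eigensheaf with eigenvalue $\sigma$ is its tensor product with a complex of vector spaces [GLC].

**(E2)** After a shift, which we fix, $\mathcal F_\sigma$ is a semisimple perverse sheaf with nilpotent singular support. This follows from [AGKRRV], [FR] and [GLC]; see [GLC, Part I, §6].

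**(E3)** The characteristic cycle of $\mathcal F_\sigma$ has multiplicity one at the point where the Kostant section meets $\mathcal M_0$. Indeed, [FR, Theorem D] identifies this multiplicity with the Euler characteristic of the suitably shifted Whittaker coefficient.

We also use the Beilinson–Drinfeld formula for the relative canonical bundle of $q$ on $H^\mu$ ([BD, §4]; [EFK, Theorem 1.1]):
$$\omega_q\cong\bar\omega|_{H^\mu},\qquad \bar\omega:=p^*\delta\otimes q^*\big(\delta^{-1}\boxtimes K^{\langle\rho,\mu\rangle}\big).\tag{2.2}$$
For reductive $G$, both $\delta$ and this formula are pulled back from the simple adjoint factors.

### 2.2. The Higgs sheaf of a semisimple perverse sheaf

In this subsection varieties are smooth and quasi-projective. A smooth map $f:X\to S$ gives
$$T^*X\xleftarrow{\ i\ }X\times_ST^*S\xrightarrow{\ \varpi\ }T^*S,$$
where $i$ is a closed embedding.

**Theorem 2.1 (Sabbah, Mochizuki).** *There are $\mathbb C$-linear functors $\mathrm{Dol}$ from semisimple algebraic perverse sheaves on $X$ to coherent sheaves on $T^*X$, with the following properties.*

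**(D1)** *For a semisimple local system $L$, the sheaf $\mathrm{Dol}(L[\dim X])$ is the spectral sheaf of its tame purely imaginary harmonic bundle. The algebraic structure is given by sections of moderate growth.*

**(D2)** *If $f$ is smooth of relative dimension $e$, then $\mathrm{Dol}(f^*P[e])\cong i_*\varpi^*\mathrm{Dol}(P)$, naturally and compatibly with composition. Moreover, $\mathrm{Dol}$ commutes with external products.*

**(D3)** *If $f$ is smooth and projective, then ${}^pH^0f_*P$ is semisimple and*
$$\mathrm{Dol}({}^pH^0f_*P)\cong R^0\varpi_*\big(Li^*\mathrm{Dol}(P)\otimes\omega_f\big),$$
*naturally and compatibly with smooth base change.*

**(D4)** *The characteristic cycle of $P$ is $\lim_{s\to0}s\cdot[\mathrm{Dol}(P)]$. Here $s$ dilates the cotangent fibres, and brackets denote the support cycle in dimension $\dim X$.*

We explain how this formulation follows from the published results. A pure twistor module has an underlying holonomic module $\mathscr M$ over the ring of $\lambda$-differential operators. This module is strict, meaning flat over the $\lambda$-line.

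On a projective variety, specialization at $\lambda=1$ is an equivalence from polarizable regular purely imaginary twistor modules of weight zero to semisimple regular holonomic $\mathcal D$-modules ([Mo1]; [Mo2, Chapter 19]). Taking intermediate extensions to a compactification gives the same equivalence for algebraic twistor modules on $X$, in the sense of [Mo3, Chapter 14]. Define $\mathrm{Dol}$ as the inverse equivalence followed by $\mathscr M\mapsto\mathscr M/\lambda\mathscr M$. The result is algebraic by GAGA on the compactification. Property (D1) is part of the construction.

External products and smooth pullbacks preserve these modules, up to a shift of weight, and are given by the usual formulas [Mo3, Lemma 11.4.2 and Chapter 14]. This gives (D2). The cohomology modules of a projective direct image are again pure, hence strict ([Sa, Chapter 6]; [Mo2, Chapter 18]). Their formation therefore commutes with specialization at $\lambda=0$ and $\lambda=1$, which gives (D3).

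For (D4), choose a local good filtration of $\mathscr M$. Its associated graded is supported on the product of a fixed conic Lagrangian with the $\lambda$-line. The cycle of its derived fibre at $\lambda_0$ is locally constant in $\lambda_0$. By strictness, this is the characteristic cycle of $\mathscr M/(\lambda-\lambda_0)\mathscr M$. At $\lambda_0=0$, the Rees construction identifies it with the stated limit.

**Passage to $\mathrm{Bun}_G$.** A *chart* is a smooth map $U\to\mathrm{Bun}_G$ from a variety. The scheme $\mathcal M_U=U\times_{\mathrm{Bun}_G}\mathcal M$ is cut out in $T^*U$ by the image of $T_{U/\mathrm{Bun}_G}\to T_U$.

Let $\mathcal F$ be a semisimple perverse sheaf on $\mathrm{Bun}_G$, and let $\mathcal F_U$ be its perverse pullback. This is semisimple: smooth pullback commutes with intermediate extension, and on strata it restricts monodromy to subgroups of finite index.

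Apply (D2) to the two projections from $U\times_{\mathrm{Bun}_G}U$. The relative tangent bundle of one projection is the pullback of $T_{U/\mathrm{Bun}_G}$ by the other. It follows that the ideal of $\mathcal M_U$ kills $\mathrm{Dol}(\mathcal F_U)$. The isomorphisms (D2) then form a descent datum, which defines the coherent sheaf $\mathrm{Dol}(\mathcal F)$ on $\mathcal M$.

### 2.3. Hitchin fibres

Let $c:\tilde C_b\to C$ be the cameral cover. Its points over $x$ are the elements $t\in\mathfrak t\otimes K_x$ with invariants $b(x)$. Let $J_b$ be the regular centralizer group scheme on $C$, and $\mathcal P_b$ its stack of torsors. Write $\check J_b$ and $\check{\mathcal P}_b$ for the corresponding objects for $\check G$. The next two facts are in [DG], [Ng, §§2–4] and [CZ, §2 and Appendix A].

**(H1)** The stack $\mathcal P_b$ acts on $\mathcal M_b$. The open substack $\mathcal M^{\rm reg}$ of everywhere regular Higgs fields is smooth over $\mathcal B$ and contains the Kostant section. Its fibre over $b$ is a $\mathcal P_b$-torsor.

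**(H2)** If $b$ is transversal, then $\tilde C_b$ is smooth and connected, each reflection has a fixed point on it, and $\mathcal M_b=\mathcal M_b^{\rm reg}$. The affine Springer fibres of $b$ have dimension zero. The stack $\mathcal P_b$ is a product of an abelian variety, a finitely generated abelian group, and the classifying stack of $Z(G)$.

Let $t\in\tilde C_b$ be unramified. It identifies $J_b$ with $T$ on the formal disc at $c(t)$. For $\eta\in X_*(T)$, modifying the trivial torsor there by $z^{-\eta}$ defines $\mathrm{AJ}_\eta(t)\in\mathcal P_b$, additively in $\eta$.

For transversal $b$, this extends to a morphism $\mathrm{AJ}_\eta:\tilde C_b\to\mathcal P_b$. It sends $t$ to the norm of the $T$-torsor $\eta(\mathcal O(t))$, which is canonically trivial away from $c(t)$.

A torsor $\mathfrak n\in\check{\mathcal P}_b$ induces a $W$-equivariant $\check T$-torsor on $\tilde C_b$ through $c^*\check J_b\to\check T$. Let $\mathfrak n_\eta$ be the line bundle associated with the character $\eta$ of $\check T$.

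**(H3)** ([DP2]; [CZ, Theorem 1.1.1 and §3].) For transversal $b$, there is an equivalence $\mathfrak n\mapsto\mathfrak L_{\mathfrak n}$ from $\check{\mathcal P}_b$ to multiplicative line bundles on $\mathcal P_b$, such that
$$\mathrm{AJ}_\eta^*\mathfrak L_{\mathfrak n}\cong\mathfrak n_\eta.$$
Its construction is compatible with products and central isogenies.

By the product decomposition in (H2), a line bundle on $\mathcal P_b$ admits a multiplicative structure exactly when it is isomorphic to all its translates. Thus $\mathfrak L_{\mathfrak n}$ defines an isomorphism class of line bundles on the torsor $\mathcal M_b$, and every translation-invariant line bundle on $\mathcal M_b$ arises this way.

Write $(\check E,\check\phi)$ as the twist of the Kostant Higgs bundle by $\mathfrak n^\sigma\in\check{\mathcal P}_b$. By definition, $\mathfrak L_\sigma=\mathfrak L_{\mathfrak n^\sigma}$.

## 3. Three lemmas on Hitchin fibres

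**Lemma 3.1.** *Let $b$ be generically regular. Let $\Gamma\subset\tilde C_b$ be a set of unramified points with cofinite image in $C$, and let $\mu_1,\dots,\mu_k$ generate $X_*(T)$. Then the $\mathrm{AJ}_{\mu_j}(t)$ with $t\in\Gamma$ generate the group of isomorphism classes of $\mathcal P_b$.*

*Proof.* The generic fibre of $J_b$ is a torus over $\mathbb C(C)$. This field and its completions are $C_1$, so torsors under tori over them are trivial. Every torus is a quotient of a quasi-trivial torus by a subtorus. The quotient map is then surjective on points over each completion, so our torus satisfies weak approximation.

A $J_b$-torsor therefore has a rational section. By smoothness it also has a section on each formal disc. Weak approximation lets us choose the rational section regular at the finitely many points outside $c(\Gamma)$. Its remaining poles express the torsor as a finite product of torsors $\mathrm{AJ}_\eta(t)$ with $t\in\Gamma$. ∎

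**Lemma 3.2.** *Let $b$ be transversal. Let $V$ be a sum of $V_\mu$ and representations $V_\nu$ with $\nu<\mu$. Then $c^*V_{\check E}$ has a quotient line bundle*
$$Q_\mu\cong\mathfrak n^\sigma_\mu\otimes c^*K^{\langle\rho,\mu\rangle}$$
*on which $\check\phi$ acts by $\langle\mu,t\rangle$.*

*Proof.* The Kostant Higgs bundle has underlying bundle $2\rho(K^{1/2})$ and Higgs field in the slice $f+\check{\mathfrak g}^e$, where $e,f$ belong to a principal $\mathfrak{sl}_2$-triple. Kostant's isomorphism
$$\check N\times(f+\check{\mathfrak g}^e)\cong f+\check{\mathfrak b}$$
is equivariant for the $\mathbb G_m$-action used in twisting by $K^{1/2}$. Hence, after pullback to $\tilde C_b$, the Higgs field is globally conjugate to $f+t$.

Projection to the highest weight space gives a quotient $c^*K^{\langle\rho,\mu\rangle}$ on which $f+t$ acts by $\langle\mu,t\rangle$. The centralizer $c^*\check J_b$ of $f+t$ lies in the opposite Borel subgroup, and its projection to $\check T$ is the canonical map. Both assertions hold where $t$ is regular, and hence everywhere by flatness. Twisting by $\mathfrak n^\sigma$ proves the lemma. ∎

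**Lemma 3.3.** *Suppose every root of $G$ is primitive in $X^*(T)$, and $b$ is transversal. Let $\mathfrak d\in\check{\mathcal P}_b$. If $\mathfrak d_\mu$ has a nonzero section for every regular dominant $\mu$, then $\mathfrak d$ is trivial.*

*Proof.* Let $\mathcal Q$ be the induced $\check T$-torsor, and $w_0$ the longest element of $W$. Equivariance gives $\mathfrak d_{-w_0\mu}\cong w_0^*\mathfrak d_\mu^{-1}$. So $\mathfrak d_\mu$ and its inverse both have nonzero sections, and $\mathfrak d_\mu$ is trivial. Regular dominant coweights generate $X_*(T)$, so $\mathcal Q$ has a global section $s$.

View a root $\alpha$ of $G$ as a map $\mathbb G_m\to\check T$, and its coroot as a map $\alpha^\vee:\check T\to\mathbb G_m$. For $u\in\check T$,
$$s_\alpha(u)/u=\alpha(\alpha^\vee(u))^{-1}.\tag{3.1}$$
By [DG] or [Ng, §2.4], $\check J_b$ consists of the sections $u$ of $(c_*\check T)^W$ such that, for each $\alpha$, we have $\alpha^\vee(u)=1$ on the fixed locus of $s_\alpha$. Primitivity makes $\alpha$ injective, so this condition is automatic by (3.1). Thus $\mathfrak d=(c_*\mathcal Q)^W$.

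For a simple root $\alpha$, the function $s_\alpha(s)/s:\tilde C_b\to\check T$ is constant. Near a fixed point of $s_\alpha$, write $s$ as a $\check T$-valued function times an invariant section. Evaluating at the fixed point shows that the constant is $s_\alpha(u_\alpha)/u_\alpha$ for some $u_\alpha\in\check T$.

The simple coroots are linearly independent, so there is $v\in\check T$ with $\alpha^\vee(v)=\alpha^\vee(u_\alpha)$ for all simple $\alpha$. By (3.1), the section $v^{-1}s$ is $W$-invariant. It trivializes $\mathfrak d$. ∎

## 4. The Hecke equation for Higgs sheaves

From now on put $\mathcal G=\mathrm{Dol}(\mathcal F_\sigma)$. Normalize the sign of Serre duality so that, for line bundles, the constant one-form $\phi\in H^0(K)$ on $\mathrm{Pic}(C)$ pulls back to $\phi$ under $x\mapsto E(x)$.

**Lemma 4.1.** *Consider a point of $H^\nu$, with trivializations in which $\beta=z^{-\nu}$. Let $\phi,\phi'$ be Higgs fields on $E,E'$, and let $\xi\in T_x^*C$. Then $p^*\phi'=q^*(\phi,\xi)$ if and only if*
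$$\beta(\phi')=\phi\ \text{ away from }x,\qquad \xi=\langle\nu,\phi(x)\rangle.$$
*This also holds in families.*

*When these conditions hold, $h(E,\phi)=h(E',\phi')$. Moreover, the trivializations can be chosen so that the semisimple part of $\phi(x)$ is some $t\in\mathfrak t\otimes K_x$, and then $\xi=\langle\nu,t\rangle$.*

*Proof.* With $x$ fixed, deformations within $H^\nu$ are governed by the vector bundle $\mathfrak a=\mathfrak g_E\cap\mathfrak g_{E'}$. The cotangent space is $H^0(\mathfrak a^*\otimes K)$, and the two pullbacks are the natural inclusions. This gives the first condition.

To move $x$, keep $E$ fixed and reglue by $(z-u)^{-\nu}$. The logarithmic derivative at $u=0$ is $\nu/z$. Its residue pairing with the Higgs field is $\langle\nu,\phi(x)\rangle$. This gives the second condition. Both computations work over any base.

The Hitchin images agree because they agree away from $x$. The component of $\phi$ of $\nu$-weight $k$ is $z^{-k}\phi'_k$. So $\phi(x)$ lies in the parabolic subalgebra $\mathfrak p_\nu$ of nonnegative weights. We may change the trivialization of $E$ by any element of the parabolic subgroup $P_\nu$, adjusting that of $E'$ to keep $\beta=z^{-\nu}$. This moves the semisimple part into $\mathfrak t$. Finally, $\langle\nu,\cdot\rangle$ is a $P_\nu$-invariant character of $\mathfrak p_\nu$ that vanishes on nilpotent elements. ∎

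Fix a dominant $\mu$. Let $\pi:\tilde H\to\overline H^\mu$ be a projective resolution that is functorial for smooth morphisms [Ko, Theorem 3.36]. It is an isomorphism over $H^\mu$. Keep the names $p,q$ for the maps from $\tilde H$. By functoriality, both are smooth, and $q$ is projective.

Functoriality also shows that $\tilde H$ is the bundle associated with a resolution of the Schubert variety, equivariant under $G[[z]]$ and changes of coordinate. This has two consequences.

First, each orbit in the resolution maps submersively onto an orbit in the Schubert variety. So the inclusion of $H^\nu$ lifts locally to $\tilde H$ through any given point above it.

Second, the orbits in the Schubert variety have connected stabilizers. The equivariant decomposition theorem therefore writes $\pi_*\mathbb C[d]$ as a sum of $\mathrm{IC}_\mu$ and shifts of $\mathrm{IC}_\nu$ with $\nu<\mu$. By (2.1),
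$${}^pH^0\big(q_*p^*\mathcal F_\sigma[d+1]\big)\cong\mathcal F_\sigma\boxtimes V_\sigma[1],\qquad V=V_\mu\oplus\bigoplus_{\nu<\mu}V_\nu^{\oplus n_\nu}.\tag{4.1}$$
Let $\mathcal V$ be the spectral sheaf on $T^*C$ of the Higgs bundle $(V_{\check E},\check\phi)$.

Let $\Lambda$ be the stack of points of $\tilde H$ together with covectors satisfying $p^*\phi'=q^*(\phi,\xi)$. It has maps
$$\mathcal M\xleftarrow{\ \mathbf p\ }\Lambda\xrightarrow{\ \mathbf q\ }\mathcal M\times T^*C.$$
Since $p$ is smooth, $\Lambda$ is closed in the pullback of $\tilde H$ to $\mathcal M\times T^*C$. Hence $\mathbf q$ is projective. By the local lifting property, **every point of $\Lambda$ above $H^\nu$ satisfies the conclusions of Lemma 4.1.**

**Proposition 4.2.** *The support of $\mathcal G\boxtimes\mathcal V$ is contained in $\mathbf q(\Lambda)$. On the open substack over which $\mathbf q$ is finite,*
$$\mathbf q_*(\mathbf p^*\mathcal G\otimes\omega_q)\cong\mathcal G\boxtimes\mathcal V.\tag{4.2}$$

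*Proof.* Take a chart $U$ and put $S=U\times C$. Let $X\to S$ be the base change of $q$. Then $X$ is itself a chart of $\mathrm{Bun}_G$ through $p$. Put
$$Y=X\times_ST^*S,\qquad \mathcal K=Li^*\mathcal G_X\otimes\omega_q,$$
where $i:Y\to T^*X$, and $\mathcal G_X$ is the sheaf on $\mathcal M_X\subset T^*X$ defined by $\mathcal G$. Applying (D1)–(D3) to (4.1) gives
$$R^0\varpi_*\mathcal K\cong\mathcal G_U\boxtimes\mathcal V,\tag{4.3}$$
compatibly with change of chart.

The scheme $i^{-1}(\mathcal M_X)$ is the base change $\Lambda_U$ of $\Lambda$. Indeed, suppose the pullback to $X$ of a covector on $S$ comes from $\mathrm{Bun}_G$ through $p$. Then it kills $T_{X/\tilde H}$, which is the pullback of $T_{U/\mathrm{Bun}_G}$. So the covector comes from $\mathrm{Bun}_G\times C$.

Thus all cohomology sheaves of $\mathcal K$ are supported on $\Lambda_U$, and $\mathcal H^0\mathcal K=\mathbf p^*\mathcal G\otimes\omega_q$. The first assertion follows from (4.3). Where $\mathbf q$ is finite, these cohomology sheaves have no higher direct images, which gives (4.2). ∎

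## 5. The support: proof of Theorem 1.1(a)

Let $m'=(E',\phi')$ lie in the support of $\mathcal G$, and put $b'=h(m')$. Fix $x\in C$ and a local coordinate $z$, which trivializes $K_x$. Represent $b(x)$ and $b'(x)$ by $t,t'\in\mathfrak t$ whose real parts $a,a'\in X_*(T)\otimes\mathbb R$ are dominant. We first show that $a=a'$.

**First inequality.** For dominant $\mu$, the number $\xi=\langle\mu,t\rangle$ is an eigenvalue of $\check\phi(x)$ on $V$. So $(m',x,\xi)$ lies in the support of $\mathcal G\boxtimes\mathcal V$. By Proposition 4.2 and Lemma 4.1, we have $\xi=\langle\nu,wt'\rangle$ for some dominant $\nu\le\mu$ and some $w\in W$. Taking real parts gives $\langle\mu,a\rangle\le\langle\mu,a'\rangle$. Approximating $a$ by positive multiples of dominant coweights, we get
$$\langle a,a\rangle\le\langle a,a'\rangle.\tag{5.1}$$

**Second inequality.** Now take a dominant $\mu$ with the same stabilizer in $W$ as $a'$. Let $\mathfrak l$ be the centralizer of $t'$. Trivialize $E'$ on the formal disc so that $\phi'(x)$ has semisimple part $t'$. Since $\operatorname{ad}\phi'(x)$ is invertible on $\mathfrak g/\mathfrak l$, conjugating order by order puts $\phi'$ in $\mathfrak l[[z]]\,dz$.

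The coweight $\mu$ centralizes $\mathfrak l$. Regluing by $z^{-\mu}$ therefore produces a Higgs bundle $m=(E,\phi)$ and a point $y\in\Lambda$ with
$$\mathbf p(y)=m',\qquad \mathbf q(y)=(m,x,\xi),\qquad \xi=\langle\mu,t'\rangle.$$

We claim that the fibre of $\mathbf q$ through $y$ is finite. Take any point of this fibre, lying above $H^\nu$. Choose trivializations as in Lemma 4.1, so that $\phi(x)$ has semisimple part $wt'$ for some $w\in W$. Then
$$\langle w^{-1}\nu,a'\rangle=\langle\mu,a'\rangle.$$
Because $\mu$ and $a'$ have the same stabilizer, $\mu$ is the unique point of the convex hull of $W\mu$ at which $\langle\cdot,a'\rangle$ is maximal. Hence $\nu=\mu$, and $w$ fixes both $\mu$ and $a'$.

It follows that the parabolic subalgebra $\mathfrak p_\mu\subset\mathfrak g_{E,x}$ attached to this modification is the sum of the generalized eigenspaces of $\operatorname{ad}\phi(x)$ whose eigenvalues have nonnegative real part. It is therefore the same for all points of the fibre. So the fibre lies in a single fibre of the affine bundle $\mathrm{Gr}^\mu\to G/P_\mu$, where $\mathrm{Gr}^\mu$ is the open orbit. It is also projective, hence finite.

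Now (4.2) applies near $\mathbf q(y)$. Its left side has nonzero stalk there, because $\mathcal G$ has nonzero fibre at $m'$. So $\xi$ is an eigenvalue of $\check\phi(x)$ on $V$. Taking real parts gives $\langle\mu,a'\rangle\le\langle\mu,a\rangle$. Positive multiples of the permitted $\mu$ approximate $a'$, so
$$\langle a',a'\rangle\le\langle a',a\rangle.\tag{5.2}$$

Adding (5.1) and (5.2) gives $|a-a'|^2\le0$, so $a=a'$.

Rescaling $z$ multiplies $t$ and $t'$ by an arbitrary $\zeta\in\mathbb C^*$. So for every $\zeta$ there is $w\in W$ with $\operatorname{Re}(\zeta t')=\operatorname{Re}(\zeta wt)$. Since $W$ is finite, one $w$ works for two $\mathbb R$-linearly independent values of $\zeta$. Then $t'=wt$. Thus $b'(x)=b(x)$ for all $x$. ∎

## 6. Invariance and rank: proof of Theorem 1.1(b)

Assume that $b$ is generically regular, and let $\mu$ be regular dominant. Call $t\in\tilde C_b$ *$\mu$-good* if
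$$\langle\mu,t\rangle\ne\langle\eta,t\rangle\quad\text{for every weight }\eta\ne\mu\text{ of }V_\mu.$$
This is a Zariski open condition. Taking $\eta=s_\alpha\mu$ shows that good points are unramified.

Good points exist. Choose $x$ outside the branch locus, and trivialize $K_x$ so that the points above $x$ have regular real part. The one with dominant real part is good for every regular dominant $\mu$.

Choose regular dominant generators $\mu_1,\dots,\mu_k$ of $X_*(T)$, and let $\Gamma$ be the set of points good for all of them. Since $c$ is finite and flat, $c(\Gamma)$ is cofinite.

Fix a $\mu$-good point $t$ over $x$, and put $\xi=\langle\mu,t\rangle\in T_x^*C$. For $(b',x')$ in a small analytic neighbourhood of $(b,x)$, let $\tau(b',x')$ be the branch of the cameral cover through $t$.

**Lemma 6.1.** *For $m\in\mathcal M_b$, the fibre $\mathbf q^{-1}(m,\xi)$ is a single point. It lies above $H^\mu$ and is the modification $\mathrm{AJ}_\mu(t)\cdot m$. Near $(m,\xi)$, the map $\mathbf q$ is a closed embedding with image the graph*
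$$\xi'=\langle\mu,\tau(h(m'),x')\rangle.$$

*Proof.* Consider a point of the fibre. Since $t$ is regular, both Higgs fields can be conjugated on the formal disc into $\mathfrak t[[z]]\,dz$, with value $t$ at $x$. They have the same invariants, and $\mathfrak t\to\mathfrak t/W$ is étale at $t$, so they become equal. Hence $\beta$ lies in their centralizer $T((z))$.

The modification is therefore $\mathrm{AJ}_\eta(t)\cdot m$ for some weight $\eta$ of $V_\mu$. Lemma 4.1 gives $\xi=\langle\eta,t\rangle$, so $\eta=\mu$ by goodness. Conversely, this modification does give a point of the fibre.

By Lemma 4.1, the part of $\Lambda$ above $H^\mu$ is the zero scheme of a relative vector field on a $\mathrm{Gr}^\mu$-bundle over $\mathcal M\times C$. The vector field is the one induced by $\phi/dz$. At our point its linearization is, up to sign, the action of $\phi/dz$ on
$$\mathfrak g[[z]]\big/\big(\mathfrak g[[z]]\cap\operatorname{Ad}(z^{-\mu})\mathfrak g[[z]]\big).$$
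The eigenvalues are values of roots on $t$, and so are nonzero. Thus $\Lambda\to\mathcal M\times C$ is étale at this point. Its local inverse is the modification by $\mu$ along the branch $\tau$. Lemma 4.1 gives the stated value of $\xi'$. ∎

**Scheme-theoretic support.** The eigenvalue $\xi$ of $\check\phi(x)$ on $V$ is simple, so $\mathcal V$ has one-dimensional fibre at $\xi$. Restrict (4.2) to $\mathcal M\times\{\xi\}$ near $\mathcal M_b$. The right side becomes $\mathcal G$. By Lemma 6.1, the left side is killed by the function
$$b'\longmapsto\langle\mu,\tau(b',x)-t\rangle.$$
For $t\in\Gamma$ and $\mu=\mu_1,\dots,\mu_k$, these functions generate, near $b$, the ideal of the subscheme $\{b'(x)=b(x)\}$.

The base $\mathcal B$ is a direct sum of spaces $H^0(K^j)$. Evaluation at sufficiently many points of $c(\Gamma)$ is an injective linear map on it. Hence these ideals together generate the maximal ideal of $b$. With part (a), this proves that $\mathcal G$ is a sheaf on $\mathcal M_b$.

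**Translation invariance.** Put $\mathcal G^\natural=\mathcal G\otimes\delta$. Restrict (4.2) to $\mathcal M_b\times\{\xi\}$. There $\mathbf p$ is translation by $\mathrm{AJ}_\mu(t)$. By (2.2), the line bundle $\omega_q$ is $\mathrm{AJ}_\mu(t)^*\delta\otimes\delta^{-1}$, up to a constant line. We obtain
$$\mathrm{AJ}_\mu(t)^*\mathcal G^\natural\cong\mathcal G^\natural.$$
By Lemma 3.1, $\mathcal G^\natural$ is isomorphic to all its translates by $\mathcal P_b$.

**Rank.** By (H1), $\mathcal G$ has constant fibre dimension on the smooth stack $\mathcal M_b^{\rm reg}$. So it is locally free there, of some rank $r\ge0$. On $\mathcal M^{\rm reg}$, the dilated cycle $s\cdot[\mathcal G]$ equals $r[\mathcal M_{s\cdot b}]$. Since $h$ is smooth there, these cycles tend to $r[\mathcal M_0]$, and $\mathcal M_0^{\rm reg}$ is reduced.

By (D4), the characteristic cycle of $\mathcal F_\sigma$ has multiplicity $r$ at the Kostant point. By (E3), $r=1$. ∎

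## 7. The line bundle: proof of Theorem 1.1(c)

Assume that $b$ is transversal. By §6, $\mathcal G^\natural$ is a translation-invariant line bundle on $\mathcal M_b$. Hence
$$\mathcal G^\natural\cong\mathfrak L_{\mathfrak n}\quad\text{for some }\mathfrak n\in\check{\mathcal P}_b.$$
We must show that $\mathfrak n\cong\mathfrak n^\sigma$. Equation (4.2) compares $\mathfrak n_\mu$ with $\mathfrak n_\mu^\sigma$ on the good locus. That leaves an unknown divisor at the remaining points of $\tilde C_b$. The next proposition shows that the divisor is effective.

**Proposition 7.1.** *For every regular dominant $\mu$, there is a nonzero morphism $\mathfrak n_\mu\to\mathfrak n^\sigma_\mu$ on the complete curve $\tilde C_b$.*

*Proof.* Use the notation $U,S,X,Y,\mathcal K$ from Proposition 4.2. Choose $U$ so that there is a point $m\in\mathcal M_U$ above $b$. Define $\overline X,\overline Y$ in the same way, with $\overline H^\mu$ in place of $\tilde H$. Factor $\varpi$ as
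$$Y\xrightarrow{\ \pi\ }\overline Y\xrightarrow{\ \bar\varpi\ }T^*S,$$
and put $\mathcal N=R^0\pi_*\mathcal K$.

*Step 1: finiteness.* By Lemma 4.1, every $R^j\pi_*\mathcal K$ is supported on modifications that carry a Higgs field in $\mathcal M_b$ to a holomorphic Higgs field. For a fixed Higgs bundle and a fixed $x$, these form the intersection of an affine Springer fibre with a Schubert variety. This intersection is finite by (H2). So the supports are finite over $T^*S$, and (4.3) gives
$$\bar\varpi_*\mathcal N\cong\mathcal G_U\boxtimes\mathcal V.$$
Finiteness also makes the adjunction map surjective:
$$\bar\varpi^*(\mathcal G_U\boxtimes\mathcal V)\twoheadrightarrow\mathcal N.\tag{7.1}$$

*Step 2: restriction to the cameral curve.* Define $\psi:\tilde C_b\to\mathcal M_b$ by $\psi(t)=\mathrm{AJ}_\mu(t)\cdot m$. This is a family of modifications of $m$ at $c(t)$. It lies in $H^\mu$ generically, and therefore in $\overline H^\mu$ everywhere. Together with the covector $(m,\langle\mu,t\rangle)$, it defines a morphism
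$$\gamma:\tilde C_b\to\overline Y.$$

Up to the constant line $\mathcal G|_m$, the pullback by $\gamma$ of the source of (7.1) is
$$\operatorname{coker}\big(\check\phi-\langle\mu,t\rangle:\ c^*(V_{\check E}\otimes K^{-1})\to c^*V_{\check E}\big).$$
This has generic rank one, so its quotient by torsion is the line bundle $Q_\mu$ of Lemma 3.2.

Define a line bundle on all of $\tilde C_b$ by
$$A=\psi^*\mathcal G\otimes\gamma^*\bar\omega\cong\psi^*\mathcal G^\natural\otimes c^*K^{\langle\rho,\mu\rangle}\cong\mathfrak n_\mu\otimes c^*K^{\langle\rho,\mu\rangle}.$$
Over $H^\mu$ we have $\mathcal N=\mathbf p^*\mathcal G\otimes\omega_q$. Thus $\gamma^*\mathcal N$ is canonically identified with $A$ on the good locus. In particular it has generic rank one, and (7.1) gives
$$\gamma^*\mathcal N/\mathrm{torsion}\cong Q_\mu.$$
We have obtained a rational isomorphism $A\dashrightarrow Q_\mu$. It remains to show that it has no poles.

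*Step 3: regularity.* Schubert varieties are normal and have rational singularities [Fa]. The complement of the open orbit has codimension at least two. So top-degree forms on the open orbit extend locally to the resolution, and (2.2) extends to a morphism
$$\pi^*\bar\omega\to\omega_q\quad\text{on }\tilde H.\tag{7.2}$$

Fix $t_0\in\tilde C_b$. Consider the scheme $Z=\overline X\times_{p,\mathrm{Bun}_G}\mathcal M_b$. The maps $\gamma$ and $\psi$ define a map $\tilde C_b\to Z$, along which the line bundle $\bar\omega\boxtimes\mathcal G$ pulls back to $A$. Let $z_0$ be the image of $t_0$, and choose a generator $s$ of $\bar\omega\boxtimes\mathcal G$ near $z_0$.

Pull $s$ back to $X\times_{p,\mathrm{Bun}_G}\mathcal M_b$ and apply (7.2). This gives a section of $\mathcal G_X\otimes\omega_q$ on an open set $O\subset T^*X$. We may take $O$ to contain the complement of the support of $\mathcal G_X$, as well as every point of the support above $z_0$. Applying $Li^*$ gives a morphism $\mathcal O\to\mathcal K$ on $i^{-1}(O)$.

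This open set contains the whole fibre $\pi^{-1}(\gamma(t_0))$. Indeed, a point of that fibre mapping into the support of $\mathcal G_X$ belongs to $\Lambda_U$. By Lemma 4.1, its Higgs field $\phi'$ agrees with that of $m$ away from $c(t_0)$. So $\phi'$ is the Higgs field of $\psi(t_0)$, and the point lies above $z_0$.

Since $\pi$ is proper, the morphism $\mathcal O\to\mathcal K$ defines a section of $\mathcal N$ near $\gamma(t_0)$. On the good locus, its pullback by $\gamma$ is the image of $s$ under the identification of Step 2. Thus $A\dashrightarrow Q_\mu$ sends a local generator at $t_0$ to a regular section.

The rational isomorphism is therefore a morphism. Cancelling $c^*K^{\langle\rho,\mu\rangle}$ proves the proposition. ∎

**The case of primitive roots.** Suppose every root of $G$ is primitive. By Proposition 7.1, Lemma 3.3 applies to $\mathfrak d=\mathfrak n^\sigma\otimes\mathfrak n^{-1}$. Hence $\mathfrak n\cong\mathfrak n^\sigma$, which proves (c) for such $G$.

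**The general case.** Primitivity fails, for example, for $\mathrm{Sp}_{2n}$. We reduce to the previous case by doubling the group. Let $Z_1$ be the centre of the derived group of $G$, and set
$$G'=(G\times G)/\{(u,u^{-1}):u\in Z_1\}.$$
The character lattice of its maximal torus consists of the pairs $(\chi_1,\chi_2)$ that agree on $Z_1$.

The roots of $G'$ are primitive. Indeed, since $\langle\alpha,\alpha^\vee\rangle=2$, a root can only be divisible by $2$. If $(\alpha/2,0)$ were a character, then $\alpha/2$ would be trivial on $Z_1$. It would then lie in the root lattice, which is impossible.

The dual group $\check G'$ is a finite central cover of $\check G\times\check G$. The diagonal embedding of $\check G$ lifts to it, because each $(\chi,\chi)$ belongs to the lattice above.

Choose a transversal $b_2\in\mathcal B$ whose branch locus is disjoint from that of $b$. This is possible because all positive powers of $K$ are globally generated. Then $(b,b_2)$ is transversal for $G'$.

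Choose a $\check G$-Higgs bundle above $b_2$ with the same topological type as $\check E$. Abel–Jacobi modifications of the Kostant bundle realize every type. Its cameral curve is irreducible, so it has no invariant reduction to a proper parabolic subgroup. It is therefore stable, and by [Si] it corresponds to an irreducible local system $\sigma_2$.

The obstruction to lifting $(\sigma,\sigma_2)$ to $\check G'$ depends only on the topological type. It vanishes because it vanishes for $(\sigma,\sigma)$. Let $\sigma'$ be a lift. It is irreducible, and (c) holds for it.

Let $j:\mathrm{Bun}_G\times\mathrm{Bun}_G\to\mathrm{Bun}_{G'}$ be the natural étale map. By (D2), (H3), and the compatibility of Kostant sections and of $\delta$ with isogenies,
$$\mathrm{Dol}(j^*\mathcal F_{\sigma'})\cong(\mathfrak L_\sigma\otimes\delta^{-1})\boxtimes(\mathfrak L_{\sigma_2}\otimes\delta^{-1}).$$

The Hecke correspondences for $G\times G$ are base changes of those for $G'$. So $j^*\mathcal F_{\sigma'}$ is a perverse Hecke eigensheaf with eigenvalue $(\sigma,\sigma_2)$, as is $\mathcal F_\sigma\boxtimes\mathcal F_{\sigma_2}$. By (E1), each is a sum of copies of $\mathcal F_{(\sigma,\sigma_2)}$. Both have Higgs sheaves of rank one, so they are isomorphic. Hence
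$$\mathrm{Dol}(\mathcal F_\sigma)\boxtimes\mathrm{Dol}(\mathcal F_{\sigma_2})\cong(\mathfrak L_\sigma\otimes\delta^{-1})\boxtimes(\mathfrak L_{\sigma_2}\otimes\delta^{-1}).$$
Restricting to a point of $\mathcal M_{b_2}$ proves (c). ∎

## 8. Consequences

*Proof of Corollary 1.2.* A very stable bundle has no nonzero nilpotent Higgs field. By (E2), $\mathcal F_\sigma|_U$ is therefore a shifted semisimple local system. Property (D1) and Theorem 1.1(c) identify its algebraic Higgs bundle with $f_*\mathfrak L_\sigma\otimes\delta^{-1}$. The prolongation of a tame harmonic bundle to a normal crossings compactification is a polystable parabolic logarithmic Higgs bundle with vanishing characteristic numbers [Mo4]. ∎

These identifications are compatible with change of chart. They therefore descend to the regularly stable locus of the coarse moduli space whenever the local system does.

**The correspondences of Dimakis–Đinh–Xu.** Take $G=\mathrm{GL}_n$ and $b$ transversal. Let $\varrho:\Sigma\to C$ be the spectral curve and $\mathcal L$ the spectral line bundle of $(\check E,\check\phi)$. The stacks $\mathcal P_b$ and $\check{\mathcal P}_b$ are both the Picard stack of $\Sigma$, and $\mathfrak n^\sigma$ is
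$$\mathcal L_0=\mathcal L\otimes\varrho^*K^{-(n-1)/2}.$$
Here (H3) is the usual autoduality: the fibre of $\mathfrak L_\sigma$ at $\mathcal O(\sum y_i)$ is $\bigotimes_i\mathcal L_0|_{y_i}$.

Over $b$, the Lagrangian correspondence $\mathbb L_H(L,d)$ of [DDX] is given by the map
$$\mathrm{pr}_2:\operatorname{Sym}^d\Sigma\to\mathcal M_b,\qquad \tilde D\mapsto\varrho^*L(\tilde D).$$
Theorem 1.1(c) therefore gives, for every $n$ and $d$,
$$\mathrm{pr}_2^*\big(\mathrm{Dol}(\mathcal F_\sigma)\otimes\delta\big)\cong\mathcal L_0^{(d)},$$
where $\mathcal L_0^{(d)}$ is the symmetric power line bundle on $\operatorname{Sym}^d\Sigma\subset\operatorname{Hilb}^d(T^*C)$. Thus their correspondence matches the symmetric power of the spectral data with the Higgs sheaf of the Hecke eigensheaf, as anticipated in [DDX, §1.4.2].
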